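\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\bS}{\mathbf S}

\begin{document}

\title{\bf Transience on oriented lattices and symmetry breaking in Heisenberg chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The simple random walk on $\Z^2$ with one-way horizontal lines is recurrent when the directions alternate, and becomes transient when they fluctuate enough. We prove that this mechanism breaks a continuous symmetry in an interacting quantum system: the nearest-neighbour Heisenberg chain with couplings of both signs, whose world lines live on such a lattice. Suppose that the partial sums of the orientations oscillate by order $r^\gamma$ in every window of length $r$, where $0<\gamma<1$. Then, for all large spins $S$, the chain has a ground state that breaks $SU(2)$. Its ordered moment is $S-S^{o(1)}$ at every site, although its magnetization density is zero. The result covers the Rudin--Shapiro sequence and other orientations generated by dynamical systems. This is the order that Fava, Jacobsen and Nahum predicted for independent signs, a case which itself remains open.
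\end{abstract}

\section{Introduction}

Random walks on oriented lattices were introduced with quantum statistical mechanics in view \cite{CP,CP2}. Campanino and Petritis proved that the walk on $\Z^2$ with one-way horizontal lines is recurrent for alternating directions and transient for independent ones. Guillotin-Plantard and Le Ny \cite{GL} extended transience to directions generated by dynamical systems. A single walker is now well understood: there is a local limit theorem \cite{CGPS} and a recurrence criterion for arbitrary directions \cite{Br}, and transience persists when the vertical lines are randomly oriented too \cite{BP}. We return here to the original motivation. In classical models, transience is what allows a continuous symmetry to break. Does transience that is due only to orientation have the same effect on a quantum system?

The natural system is the Heisenberg chain with ferromagnetic and antiferromagnetic bonds. Let $\eps_y=\pm1$ be the direction of spin $y$ in a classical ground state. In imaginary time $\tau$, linear spin waves are governed by $\eps_y\partial_\tau+\Delta_y$, the generator of a walk whose line $y$ is oriented by $\eps_y$. The alternating orientation is the antiferromagnet, which does not order \cite{Sh}. Orientations of nonzero mean give ferrimagnets, which order because their total spin is extensive \cite{LM}. Independent symmetric signs were studied by renormalization in \cite{WFSL}. Fava, Jacobsen and Nahum \cite{FJN} argued from spin-wave theory and numerics that this chain orders for large spin, with dynamical exponent $3/2$. This matches the scaling $(n^{3/4},n^{1/2})$ of the oriented walk in \cite{GL}. Other mechanisms for breaking a continuous symmetry in one dimension rely on frustration-free Hamiltonians \cite{WKL} or on tuning to a critical point \cite{Na}.

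We prove order at large spin for every orientation that wanders uniformly with a positive exponent. We know of no earlier proof of symmetry breaking for a nearest-neighbour Heisenberg chain with couplings of comparable size and zero magnetization density. Independent signs do not wander uniformly, and our theorem does not cover them.

We use the loop representation \cite{To,AN,U}. Once the finite loops are removed, the remaining ones have the hitting probabilities of a random walk. For the interchange process this appears in \cite[Section 2.3]{X1}, and a variance identity close to our Lemma \ref{pins}(ii) appears in \cite{X2}. Our use of pins, stable polynomials and a self-improving bound is in the spirit of the recent solution of the ferromagnet in dimension $d\ge3$ \cite{OA}. The difficulty specific to our problem is that space-time is two-dimensional. Transience comes only from the orientation, and a very sparse family of finite loops could cancel its effect. Propositions \ref{flux} and \ref{gain} overcome this.

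Section 2 states the result and Section 3 proves it. Section 4 gives examples, and Section 5 discusses what is left open.

\section{Model and results}

\subsection{Spin chains and their orientations}

Let $S\in\{\frac12,1,\frac32,\dots\}$, and let $\bS_y=(S^1_y,S^2_y,S^3_y)$, $y\in\Z$, be spin-$S$ operators. Consider the formal Hamiltonian
\[
H=\sum_{y\in\Z}J_y\,\bS_y\cdot\bS_{y+1},\qquad K^{-1}\le|J_y|\le1 .
\]
A state $\omega$ is a \emph{ground state} if $\omega(A^*[H,A])\ge0$ for all local $A$. The \emph{orientation} of the chain is a sequence $\eps\in\{-1,1\}^\Z$ with $J_y=-|J_y|\eps_y\eps_{y+1}$. It is unique up to a global sign. For an interval $I$, put $\eps(I)=\sum_{y\in I}\eps_y$.

\begin{definition}
The orientation \emph{wanders uniformly} with exponent $\gamma\in(0,1)$ if, for every finite interval $I$,
\begin{equation}\label{W}
K^{-1}|I|^\gamma\le\max_{I'\subset I}|\eps(I')|\le K|I|^\gamma ,
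\end{equation}
where the maximum is over subintervals.
\end{definition}

\subsection{Long-range order}

\begin{theorem}\label{main}
For all $\gamma\in(0,1)$, $K\ge1$ and $\delta>0$ there is $S_0$ with the following property. If $S\ge S_0$ and \eqref{W} holds, then $H$ has a ground state $\omega$ such that, for all $y,y'\in\Z$,
\[
\eps_y\,\omega(S^3_y)\ge S-S^\delta,\qquad
\eps_y\eps_{y'}\,\omega(\bS_y\cdot\bS_{y'})\ge S^2-S^{1+\delta}.
\]
Its magnetization density is zero: $|\sum_{y\in I}\omega(S_y^3)|\le(K+1)S|I|^\gamma$ whenever $|I|\ge2S$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item The state $\omega$ is obtained by applying the field $h\eps_y$ and letting $h\downarrow0$ after the thermodynamic limit. Its rotations form a continuum of ground states. Their average is an $SU(2)$-invariant ground state with long-range order.
\item The order parameter $\sum_y\eps_yS^3_y$ does not commute with $H$. The total spin of the ground states on an interval $I$ is only $S|\eps(I)|=o(|I|)$ \cite{LM}, so it does not account for the order.
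\end{enumerate}

\section{Proofs}

\subsection{The oriented loop model}

Put $N=2S$ and $m=\lceil\log^2N\rceil$, and let $L$ be a multiple of $2m$. Close $[-L/2,L/2)$ into a ring. Then \eqref{W} holds on its arcs with $2K$ in place of $K$. Let $\langle\cdot\rangle$ be the Gibbs state at inverse temperature $L$ of
\[
H_{L,h}=-\frac2N\sum_y\lambda_y\eps_y\eps_{y+1}\,\bS_y\cdot\bS_{y+1}-h\sum_y\eps_yS_y^3,
\qquad\lambda_y=\frac{|J_y|}{100},\quad h>0 .
\]
A \emph{site} is a point $z=(n,y)$ of $(\Z/L\Z)^2$, with time $n$ and line $y$. Distances are in the supremum norm. We build a random Eulerian directed graph $\cG$ as follows.
\begin{itemize}
\item Each site $z$ has two vertices $z^-,z^+$, its \emph{hubs}, and $N$ edges from $z^-$ to $z^+$, its \emph{probes}.
\item There are $N$ \emph{segments} from $(n,y)^+$ to $(n+\eps_y,y)^-$, each a copy of the corresponding unit time interval. The \emph{cell} $(n,y)$ consists of the probes at $(n,y)$ and the segments of line $y$ between times $n$ and $n+1$.
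\item Each segment of cell $(n,y)$ is glued to each segment of cell $(n,y+1)$ at the times of a Poisson process of rate $2\lambda_y/N$. The resulting vertices are \emph{links}, located at $(n,y)$. They cut the segments into edges.
\item Each segment carries Poisson marks of rate $h$. An edge is \emph{marked} if it carries a mark.
\end{itemize}
A \emph{transition system} assigns to every vertex a bijection from incoming to outgoing edges. It partitions the edges into directed \emph{loops}. A \emph{hole} is a loop with no marked edge. Choose all the Poisson processes and uniform bijections independently, weight by $2^{\#\text{holes}}$, and normalize. Call the resulting law $\mu$ and its expectation $\E$. A link is \emph{active} if the loops change line there, and \emph{idle} otherwise.

Colour each hole ``down'' or ``up'' with probability $\frac12$, and all other loops up. This is the path measure of $\langle\cdot\rangle$, and the number of down probes at $(0,y)$ represents $S-\eps_yS^3_y$ \cite{To,AN,U}. To recall why, write each spin as the symmetric part of $N$ spins $\frac12$, and rotate those with $\eps_y=-1$ by $\pi$ about the second axis. Up to a constant, $-H_{L,h}$ becomes a sum of one-spin terms $h|{\uparrow}\rangle\langle{\uparrow}|$ and of two-spin terms. Each two-spin term is $\lambda_y/N$ times the transposition if $\eps_y=\eps_{y+1}$, and $\lambda_y/N$ times $\sum_{s,s'}|ss\rangle\langle s's'|$ otherwise. The Poisson expansion produces the marks and active links. The hubs are symmetrizers, and idle links change nothing.

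For probes $x',x$, write $x'\to x$ if the loop, followed after $x'$, reaches $x$ before any marked edge. Put $g(x',x)=\mu(x'\to x)$. For a probe $x$ on line $y$,
\begin{equation}\label{mag}
\eps_y\langle S_y^3\rangle=S\,(1-g(x,x)).
\end{equation}
Let $G$ be the union of the loops that are not holes. Let $G^x$ be the union of $G$ and the loop through $x$.

Given everything else, the idle links are Poisson with rate $\lambda_y/N$. Adding a link changes the number of holes by at most one. Hence the process of all links is stochastically dominated by the Poisson process of rate $4\lambda_y/N$ \cite{GK}.

\subsection{Loops and random walks}

Let $G'$ be a finite Eulerian directed graph, and write $e^-,e^+$ for the tail and head of an edge. The \emph{walk} on $G'$ follows a uniform outgoing edge at each step. Put
\[
\Delta u(v)=\sum_{e^-=v}\big(u(e^+)-u(v)\big),\qquad
\cE(u)=\sum_e\big(u(e^+)-u(e^-)\big)^2=-2\sum_vu(v)\Delta u(v).
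\]
Let $P$ be a set of edges, called \emph{pins}, that meets every component. Let $Z>0$ be the number of transition systems in which every loop meets $P$. For a loop $\ell$, let $Z\nu(\ell)$ be the number of systems in which $\ell$ is the only loop missing $P$. Start the walk by traversing $e$, and stop it once it has traversed a pin. Let $\Gamma(e,e')$ be its expected number of traversals of $e'$, the initial step included.

\begin{lemma}\label{pins}
{\rm(i)} Choose one of the $Z$ systems uniformly. The first pin after an edge $e$ on its loop has the law of the first pin traversed by the walk from $e^+$.

{\rm(ii)} We have $\nu(\ell\ni e)=\Gamma(e,e)-1$. For a real function $w$ on edges, with $w(\ell)=\sum_{e\in\ell}w(e)$,
\[
\sum_\ell\nu(\ell)w(\ell)^2\le Q(w):=\sum_{e,e'}w(e)\Gamma(e,e')w(e').
\]
\end{lemma}

\begin{proof}
(i) Fix $x\in P$, and let $f(e)$ be the probability that the next pin after $e$ is $x$. Suppose that $e,e'$ have the same head and different next pins. Exchanging their successors exchanges these pins and creates no loop missing $P$. This involution shows that $f(e)$ depends only on $e^+$. Summing over the edges entering $v$ gives
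\[
\deg(v)f(v)=\sum_{e^-=v}\big(\one_{e=x}+\one_{e\notin P}f(e^+)\big).
\]
The hitting probability of the walk is the unique solution.

(ii) Call \emph{string} a maximal piece of a loop whose last edge, and no other, is a pin. We claim that
\[
\Gamma(e,e')=\mathbb P(e\text{ equals or precedes }e'\text{ on a string})+\nu(\ell\ni e,e'),
\]
where $\mathbb P$ is the uniform law of (i). This is trivial if $e\in P$, and follows from (i) if $e'\in P$. Otherwise apply (i) to $P\cup\{e'\}$, which has $Z'$ systems. Those in which $e'$ is not its own next pin are the $Z$ original ones, so $Z'=Z\Gamma(e',e')$. The number of those in which the next pin after $e$ is $e'$ is therefore $Z(\Gamma(e,e')-\one_{e=e'})$, which proves the claim. It follows that
\[
Q(w)=\tfrac12\,\E\sum_{\text{strings }s}w(s)^2+\tfrac12\sum_ew(e)^2+\sum_\ell\nu(\ell)w(\ell)^2 .\qedhere
\]
\end{proof}

We draw three consequences. Let $p^x(v)$ be the probability that the walk on $G^x$ from $v$ traverses the probe $x$ before any marked edge. Let $\mu^x$ be defined like $\mu$, but without the weight $2$ for a hole through $x$. Then $\frac12\le d\mu/d\mu^x\le2$. Conditioning on $\cG$ and on the other holes, Lemma \ref{pins}(i) gives
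\begin{equation}\label{hit}
\mu^x(x'\to x\mid G^x)=\one_{x'\in G^x}\,p^x(x'^+).
\end{equation}

Next, let $P$ consist of $x$ and the marked edges. Exactly one pin has $x$ as its next pin, so $\sum_{e\in P}p^x(e^+)=1$. Also $\Delta p^x(v)=\sum_{e\in P,\,e^-=v}(p^x(e^+)-\one_{e=x})$. With $\theta=1-p^x(x^+)$, we obtain
\begin{equation}\label{energy}
\|\Delta p^x\|_1\le2\theta,\qquad\cE(p^x)\le\min\{4\theta,\,2p^x(x^-)\},\qquad p^x(e^+)\le\theta\ \text{ for marked }e.
\end{equation}

Finally, write $\nu_{G'},\Gamma_{G'}$ when the pins are the marked edges of $G'$. Say that a hole \emph{touches} $G$ if it shares a vertex with $G$. Fixing $\cG$ and all holes but one, and counting systems, gives for any function $F$
\begin{equation}\label{insert}
\E\sum_{\text{holes }\ell\text{ touching }G}F(G\cup\ell,\ell)=2\,\E\sum_\ell\nu_G(\ell)F(G,\ell).
\end{equation}

\subsection{A Gaussian inequality}

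The next lemma is a form of Newman's inequality \cite{Ne}. For a set $Y$ of probes, let $W_1$ be the number of pairs $(x',x)\in Y^2$ with $x'\to x$, and put $\sigma(Y)=\E W_1$. Let $k(Y)$ be the largest number of probes of $Y$ on a single string or hole, the pins being the marked edges.

\begin{lemma}\label{gauss}
With $\sigma=\sigma(Y)$, and for every $j\ge1$,
\[
\mu(Y\text{ lies on holes})\le\frac{(2\sigma)^{|Y|}}{|Y|!},\qquad
\E\,k(Y)^{2j}\le C_j(\sigma+1)^j,\qquad
\E W_1^2\le C(\sigma+|Y|)^2 .
\]
\end{lemma}

\begin{proof}
View a pair $x'\to x$ as the arc from the midpoint of $x'$ to that of $x$. Let $W_j$ count the sets of $j$ such arcs with disjoint interiors. We show that
\begin{equation}\label{Wj}
\E W_j\le(2\sigma)^j/j!\,.
\end{equation}
This suffices. If $Y$ lies on holes, then $W_{|Y|}\ge1$. If the strings and holes carry $k_1,k_2,\dots$ probes of $Y$, then
\[
W_j\ge\binom{k_i}{2j},\qquad W_1\le\sum_ik_i^2,\qquad
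W_2\ge\sum_i\binom{k_i}4+\sum_{i<i'}\binom{k_i}2\binom{k_{i'}}2 ,
\]
and the last two inequalities give $W_1^2\le C(W_2+|Y|^2)$.

At the midpoint of each probe of $Y$, place a \emph{sink} followed by a \emph{source}. Consider the colourings in which marked edges are up, and the colour changes along a loop only at a sink (down to up) or a source (up to down). Let $c_j$ be the expectation of $2^{-\#\text{holes}}$ times the number of colourings that use $j$ sources. Such a colouring consists of $j$ disjoint down arcs and a colour for each hole containing none of them. Thus $c_0=1$, $c_1\le\sigma$ and $c_j\ge2^{-j}\E W_j$. If $\sum_jc_jt^j$ has only real zeros, then $c_j\le c_1^j/j!$ and \eqref{Wj} follows.

A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. We include the zero polynomial. Stability is preserved by products, limits, identification of variables, real specialization, and derivatives in nonnegative directions. For multi-affine polynomials it is also preserved by $f\mapsto(1-q)f+qf\circ\tau$, where $q\in[0,1]$ and $\tau$ transposes two variables \cite[Theorem 4.20]{BBL}.

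Discretize time, so that active links and marks occur independently, with small probabilities $q$, at finitely many vertices. At each vertex, give an incoming edge a factor $z$ if it is down, and an outgoing edge a factor $w$ if it is up. The averaged vertex polynomials are
\[
\begin{array}{ll}
\text{link:}&(1-q)(z_1+w_1)(z_2+w_2)+q(z_1+w_2)(z_2+w_1),\\[2pt]
\text{hub:}&\frac1{N!}\sum_\pi\prod_i(z_i+w_{\pi(i)}),\\[2pt]
\text{mark:}&(1-q)z+w,\\[2pt]
\text{source:}&z+w+t,\\[2pt]
\text{sink:}&\xi z+\xi w+zw\quad\text{at }\xi=1 .
\end{array}
\]
All are stable. For the hub, note that a uniform permutation is a limit of products of lazy transpositions. Summing over the colour of an edge applies $(\partial_z+\partial_w)|_{z=w=0}$ to its two variables. After doing so for every edge and refining the discretization, we obtain a positive multiple of $\sum_jc_jt^j$. It is stable with real coefficients, so its zeros are real.
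\end{proof}

\subsection{The bootstrap hypothesis and the geometry of $G$}

Put $\alpha=\gamma/400$. Until Section \ref{end} we assume that, for all probes $x',x$,
\begin{equation}\tag{H}
g(x',x)\le\min\{N^{-1/2},\,|x-x'|^{-\alpha}\}.
\end{equation}
We shall deduce the same bound with a factor $\frac12$. Throughout, $N$ is large in terms of $\gamma,K$, and $L$ is large in terms of $N$. Constants may depend on $\gamma$, $K$ and auxiliary exponents, but never on $N,h,L$ or the position.

A statement \emph{at scale $r$}, where $N\le r\le L^{1/100}$, concerns objects in a given square of side $r^{10}$. It holds \emph{w.h.p.}\ if it fails with probability at most $C_Ar^{-A}$ for every $A$. We write $X\prec X'$ if $X\le r^\eta X'$ w.h.p.\ for every $\eta>0$. Polynomially many such statements hold simultaneously, and they also hold under $\mu^x$.

Fix a small $\eta>0$ and put $b=r^\eta$. A component is \emph{large} if its diameter is at least $b$, and \emph{small} otherwise. The symbol $\nabla$ denotes nearest-neighbour differences.

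\begin{lemma}\label{geom}
At scale $r$, w.h.p.\ the following hold for every union of loops $G'\supset G$.

{\rm(i)} Each cell has at most $Nb$ edges. Each square of side $b$ contains a probe in a large component of $G$. Each hole of diameter at least $b$ touches $G$.

{\rm(ii)} There are vertices $v_z$ of $G$, with $|v_z-z|\le b$, that have the following property. Given $u$ on $G'$, put $U(z)=u(v_z)$. Let $\tilde u$ equal $u$ on large components, and equal $U(z)$ on each small one, for some site $z$ of that component. Then
\[
N|\nabla U(z)|^2+\sum_{e\in G'\text{ in cell }z}\big(\tilde u(e^\pm)-U(z)\big)^2\le b^C\cE_z(u),
\]
where $\cE_z$ is the part of $\cE$ coming from edges within distance $Cb$ of $z$.

{\rm(iii)} If $r$ is at most a fixed power of $N$, each site has at least $N/2$ probes in a large component of $G$.
\end{lemma}

\begin{proof}
A \emph{cluster} is a maximal family of segments connected by links. A segment is \emph{free} if it lies in $G$ and has no active link. Divide the sites into $m\times m$ blocks. A block $B$ is \emph{good} if the following hold in the concentric square $B^+$ of side $5m$.
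\begin{enumerate}
\item[(a)] Each cell meets at most $N/8$ links, and each cluster meeting $B^+$ has at most $m$ links.
\item[(b)] Each site has at most $N/8$ probes on holes.
\item[(c)] If cells $(n,y)$ and $(n,y+1)$ both have at least $3N/4$ free segments, at least $\lambda_yN/4$ links join these free segments.
\end{enumerate}
Under (a) and (b), every cell has at least $3N/4$ free segments. So in a good block all hubs of $B^+$ are connected in $G$.

Each condition fails with probability $O(N^{-A})$ for every $A$. For (a), use the dominating Poisson process. There a segment meets at most $0.08$ links on average, so cluster sizes have exponential tails. For (c), use the conditional law of the idle links. For (b), choose $k=\lfloor N^{1/4}\rfloor$ probes of the site at random. By (H) they have $\sigma\le1$, so Lemma \ref{gauss} bounds the probability of failure at that site by $16^k2^k/k!$. This proves (iii).

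\emph{Case $r\le N^{2/\eta}$.} W.h.p.\ all blocks are good, which gives (i). Take $v_z=z^-$. The two hubs of a site, and the hubs of adjacent sites, are joined in $G$ by $cN$ paths of length at most $Cm$, each edge being used at most $Cm$ times. A link of $G'$ is joined to a hub inside its own cluster, unless its whole component lies in that cluster and is therefore small. The Cauchy--Schwarz inequality along these paths gives (ii), with $Cm^C$ in place of $b^C$.

\emph{Case $r>N^{2/\eta}$.} Now $N\le\sqrt b$. We first exclude long $*$-connected paths of bad blocks, by the tree argument of \cite{Ra}. Fix an integer $\Lambda\ge100$ with $\Lambda^{\alpha/2}\ge4$, and measure distances in blocks. A path of diameter $\Lambda^{j+1}$ contains two subpaths of diameter $\Lambda^j$ at distance at least $\Lambda^{j+1}/2$. Record their positions to precision $\Lambda^j$, and iterate. A path from a given block thus contains one of at most $C^{2^j}$ sets of $2^j$ blocks. In each set the mutual distances exceed $100$, and at most $2^i$ blocks lie within distance $\Lambda^i$ of any one of them.

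If all blocks of such a set are bad, one of the three conditions fails in $k\ge2^j/3$ of them. For (a) and (c), the probability for given blocks is at most $N^{-k}$, by the independence properties just used. For (b), let $Y$ consist of one uniform probe from each of the $k$ squares $B^+$. By (H),
\[
\sigma(Y)\le Ck\sum_{i\ge0}2^iN^{-1/4}\Lambda^{-\alpha i/2}\le CkN^{-1/4}.
\]
When (b) fails, the chosen probe lies on a hole with probability at least $1/(200m^2)$. Lemma \ref{gauss} therefore bounds the probability by $(Cm^2N^{-1/4})^k$. For large $N$, a bad path of diameter $\Lambda^{j+1}$ from a given block has probability at most $2^{-2^j}$.

So w.h.p.\ all bad $*$-components have diameter at most $b/100$, measured in sites. Call a good block \emph{exterior} if none of them surrounds it. Their outer boundaries are connected \cite{Ti}. By detouring along these boundaries, two exterior blocks at distance $s$ are joined by good blocks within distance $s+b$. Every path of diameter $b/2$ in $\cG$ visits an exterior block $B$, and by (a) it then visits a hub of $B^+$. Together with a Poisson tail bound, this gives (i).

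Let $v_z$ be a nearest hub of an exterior block. Every vertex of a large component of $G'$ within distance $2b$ of $z$ is joined to $v_z$ within distance $Cb$. This neighbourhood has at most $b^C$ edges and $N\le b$, so (ii) follows.
\end{proof}

\subsection{Horizontal transport}

In this subsection $G'$ is either $G$, or $G$ together with one hole. Let $\varrho(n,y)$ be $\eps_y$ times the fraction of the probes at $(n,y)$ that lie in $G'$. Let $N\jmath(n,y)$ be the net number of jumps from line $y$ to line $y+1$ made by the loops of $G'$ during $(n,n+1)$. Then
\begin{equation}\label{cons}
\varrho(n+1,y)-\varrho(n,y)=\jmath(n,y-1)-\jmath(n,y).
\end{equation}
The vertical current $\jmath$ is no larger than white noise. We prove this by a complex rotation, as in \cite{KT}.

\begin{lemma}\label{current}
At scale $r$, for deterministic $V$, we have $|\sum\jmath V|\prec\|V\|_2$ simultaneously for all $G'$. For a rectangle $R$, we have $|\sum\jmath V|\prec|R|^{1/2}\|\nabla V\|_2$ simultaneously for all $G'$ and all $V$ vanishing outside $R$.
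\end{lemma}

\begin{proof}
Let $\|V\|_2=1$. Let $D$ be the sum of $\pm V(n,y)$ over the jumps of the down loops, the sign being that of the jump. Only links whose two passages have different colours contribute. These are the off-diagonal matrix elements of the bonds, and opposite jumps correspond to adjoint elements. Hence
\[
\E e^D=\operatorname{Tr}\prod_{n=1}^Le^{-A_n}\Big/\operatorname{Tr}e^{-LH_{L,h}},
\]
where $A_n$ is $H_{L,h}$ with these elements multiplied by $e^{\pm V(n,y)}$. The Hermitian part of $A_n$ differs from $H_{L,h}$ by at most $CN\sum_y(\cosh V(n,y)-1)$ in norm. We use H\"older's inequality for traces and the Schatten norm bound $\|e^{-A}\|_L\le\|e^{-\operatorname{Re}A}\|_L$ \cite[Theorem IX.3.1]{Bh}. They give $\E e^{\pm D}\le e^{CN}$, so $|D|\prec N$.

The jumps of all loops together cancel, so $-N\sum\jmath V$ is the corresponding sum over the holes outside $G'$. Given the loops, with probability at least $\frac12$ no loop of $G'$ is down. Reversing the colours of the other holes then shows that $|D|\ge\frac N2|\sum\jmath V|$ with conditional probability at least $\frac14$. This proves the first assertion.

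For the second, apply the first to an orthonormal basis of Dirichlet eigenfunctions of the lattice Laplacian on $R$. The inverse eigenvalues sum to at most $C|R|\log(2|R|)$, and Cauchy--Schwarz concludes.
\end{proof}

Let $R=A\times I$ be a rectangle with $T$ times and $d\le T$ lines. Let $\Psi_R^2$ be the mean of $(\sum_{y\in I'}\varrho(n,y))^2$ over $n\in A$ and subintervals $I'\subset I$. A \emph{test function} on $R$ is a product $F(n,y)=\chi(n)\varphi(y)$ that vanishes outside $R$ and satisfies
\[
|\chi|,|\varphi|\le1,\qquad|\chi'|\le C/T,\qquad|\nabla\varphi|\le C/d,\qquad|\nabla^2\varphi|\le C/d^2 .
\]
Here $\chi'(n)=\chi(n)-\chi(n-1)$, and we require $\chi'$ to vanish outside $A$ and $\varphi$ to vanish at the ends of $I$. Put $\Phi(n)=\sum_y\varrho(n,y)\varphi(y)$. By summation by parts, the mean of $|\Phi|$ over $A$ is at most $C\Psi_R$.

\begin{lemma}\label{transport}
At scale $r$, w.h.p.\ the following holds for all $G'$, $R$, $F$ and all $u:G'\to[0,1]$. Let $NE$ be the part of $\cE(u)$ coming from edges within distance $Cb$ of $R$, and let $\bar U(n)$ be the mean of $U(n,\cdot)$ over $I$. Then
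\[
\Big|\frac1N\sum_vF(v)\Delta\tilde u(v)+\sum_n\chi'(n)\Phi(n)\bar U(n)\Big|
\le b^C\Big[\Big(\Psi_R\sqrt{\tfrac dT}+\sqrt{\tfrac Td}\Big)\sqrt E+\frac Td\Big].
\]
\end{lemma}

\begin{proof}
The sum over $v$ equals $\sum_eF(e^-)(\tilde u(e^+)-\tilde u(e^-))$. Replace $F(e^-)$ by the value $F(e)$ at the cell of $e$. The sum becomes
\[
-\sum_v\tilde u(v)\Big(\sum_{e^-=v}F(e)-\sum_{e^+=v}F(e)\Big).
\]
Now replace $\tilde u(v)$ by the value of $U$ at the site of $v$. Since $|\nabla F|\le C/d$, Lemma \ref{geom} and Cauchy--Schwarz bound the cost of each replacement by $Nb^C\sqrt{TE/d}$. Collecting hubs and links separately leaves
\[
-N\sum_{n,y}U(n,y)\Big(\varrho(n,y)\chi'(n)\varphi(y)+\jmath(n,y)\chi(n)\big(\varphi(y+1)-\varphi(y)\big)\Big).
\]
On $R$ we have $\|\nabla U\|_2\le b^C\sqrt E$. In the first term, replace $U$ by $\bar U$. Summation by parts and the Poincar\'e inequality in $y$ bound the error, divided by $N$, by $CT^{-1}\Psi_R\sqrt{Td}\,\|\nabla U\|_2$. By Lemma \ref{current}, the second term divided by $N$ is at most $b^C\sqrt{Td}\,(\|\nabla U\|_2/d+\sqrt{Td}/d^2)$.
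\end{proof}

\subsection{From averaged to pointwise hitting estimates}

A \emph{tile of height $d$} is a rectangle with $d$ lines and $\lceil d^{1+\gamma/2}\rceil$ times. We identify it with its set $Y$ of probes. For $a\in(0,1]$, consider the condition
\begin{equation}\tag{T$_a$}
\sigma(Y)\le N|Y|^2d^{-a}\quad\text{for every tile of height }d\le L^{1/100}.
\end{equation}
Hypothesis (H) implies (T$_\alpha$).

\begin{lemma}\label{point}
Assume {\rm(T$_a$)}. At scale $r$, for every probe $x$,
\[
\max_{|v-x|\ge r}p^x(v)\prec N^2r^{-a/8}.
\]
\end{lemma}

\begin{proof}
Let $d=\lfloor r^{1/4}\rfloor$, and let $Y$ be a tile of height $d$ within distance $r$ of $x$. At most $k(Y)$ probes $x'\in Y$ satisfy $x'\to x$, and $k(Y)\prec\sqrt N|Y|d^{-a/2}$ by Lemma \ref{gauss}. Since $k(Y)$ is polynomially bounded, Markov's inequality gives the same bound for its conditional expectation. By \eqref{hit},
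\[
\sum_{x'\in Y\cap G^x}p^x(x'^+)\prec\sqrt N|Y|d^{-a/2}.
\]
By Lemma \ref{geom}(i), each such tile therefore has a vertex in a large component at which $p^x\prec N^2d^{-a/2}$.

Let $|v-x|\ge r$ and $p^x(v)>0$. By the maximum principle, there is a path from $v$ to $x^-$ on which $p^x\ge p^x(v)$. It meets at least $cr/d^{3/2}$ of the above tiles with disjoint $Cb$-neighbourhoods. Since $\cE(p^x)\le4$, one of these neighbourhoods carries energy at most $Cd^{3/2}/r$. By Lemma \ref{geom}(ii), the oscillation of $p^x$ over the large components in that tile is $\prec d^{3/2}r^{-1/2}\le r^{-1/8}$.
\end{proof}

\begin{lemma}\label{green}
Put $\kappa=\alpha\gamma/100$, and let $x$ be a probe.

{\rm(i)} At scale $N$, $\max_vp^x(v)\prec1/N$.

{\rm(ii)} At any scale $r$, $\max\{p^x(v):|v-x|\ge r^{\gamma/2}/4\}\prec r^{-\kappa}$.

{\rm(iii)} At any scale $r$, $\Gamma_{G^x}(x,x)\prec1$ on the event that $x\in G$ or the loop of $x$ touches $G$.
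\end{lemma}

\begin{proof}
(i) Let $D=N^{24/\alpha}$. By Lemma \ref{point}, $p^x\prec1/N$ at distance at least $D$ from $x$. In a square of side $3D$, every function satisfies $|U(z)-U(z')|^2\le C\log D\,\|\nabla U\|_2^2$. Lemma \ref{geom}(ii),(iii) and \eqref{energy} then give
\[
p^x(x^-)\prec\frac1N+\sqrt{\frac{p^x(x^-)}N}.
\]
Hence $p^x(x^-)\prec1/N$, and $p^x$ is maximal at $x^-$.

(ii) Use (i) if $r\le N^{1/\kappa}$. Otherwise use Lemma \ref{point} at scale $r^{\gamma/2}/4$.

(iii) Here $\Gamma_{G^x}(x,x)=1/\theta$, with $\theta$ as in \eqref{energy}. If $b\le N^{24/\alpha}$, use (i). Otherwise Lemma \ref{point} shows that w.h.p.\ $p^x\le\frac12$ at distance at least $b$ from $x$. Suppose $\theta\le\frac14$. The component of $x$ contains a marked edge. So a path of at most $b^C$ edges leads from $x^+$, where $p^x\ge\frac34$, to a vertex where $p^x\le\frac12$. Thus $\frac1{16}\le b^C\cE(p^x)\le4b^C\theta$. As $\eta$ is arbitrary, this proves (iii).
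\end{proof}

\subsection{The holes do not cancel the orientation}

For an interval $I$, let $Y_I$ be the set of probes in $\{0\}\times I$. Write $\eps(x)$ for the orientation of the line of a probe $x$, and put
\[
a_I(\ell)=\frac1N\sum_{x\in\ell\cap Y_I}\eps(x),\qquad X_I=\sum_{\text{holes }\ell}a_I(\ell).
\]
For $G$ we have $\sum_{y\in I}\varrho(0,y)=\eps(I)-X_I$. In particular $X_I=X_I(G)$ is a function of $G$, and the same function takes the value $X_I-a_I(\ell)$ at $G\cup\ell$.

\begin{proposition}\label{flux}
If $N\le r\le L^{1/100}$ and $|I|\le r$, then
\[
\E\Big[X_I^2+\sum_{\text{\rm holes }\ell}a_I(\ell)^2\Big]\le Cr^{2\gamma-\kappa/2}.
\]
\end{proposition}

\begin{proof}
Let $B^2$ be the maximum of the left side over all $|I|\le r$. By invariance under time shifts, $B$ bounds the same quantities at every integer time. Fix $I$, drop it from the notation, and put $d_0=r^{\gamma/2}$. In Steps 1 and 2 the graph is $G$, and $Y=Y_I\cap G$.

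\emph{Step 1: long excursions.} Cover the lines of $I$ at distance at least $d_0$ from its ends by $O(\log r)$ intervals $I_i$, of length at least $d_0/4$, whose triples $3I_i$ lie in $I$. For one of them, put $d=3|I_i|$ and $R_T=[-T,T]\times3I_i$. Define
\[
M_i=1+\Big(\sum_{T\text{ dyadic},\ d\le T\le r^3}\Psi_{R_T}^2\Big)^{1/2},\qquad M=d_0+\sum_iM_i .
\]
By the upper bound in \eqref{W},
\begin{equation}\label{M}
(\E M^2)^{1/2}\le C(\log r)^2(r^\gamma+B).
\end{equation}
Choose the dyadic $T\in[M_id,2M_id)$. It is at most $r^3$ because $\Psi_{R_T}\le d$. Let $u(v)$ be the probability that the walk from $v$, ignoring marks, leaves $R_T$ before traversing a probe at time $0$. Put $q(x)=u(x^+)$ for $x\in Y$ on a line of $I_i$, choosing one $i$ for each such $x$. Put $q(x)=1$ for the remaining $x\in Y$. We claim that
\begin{equation}\label{q}
\frac1N\sum_{x\in Y}q(x)\prec M .
\end{equation}

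Inside $R_T$, the function $u$ is harmonic except at the hubs $z^-$ of time $0$. There $u=0$, and $\Delta u$ is the sum of $u(x^+)$ over the probes of $G$ at $z$. Hence $u\Delta u=0$, and $\Delta(u^2)(v)$ is the energy of the edges leaving $v$. Also $u=0$ on every component contained in $R_T$.

Fix $k$, and take nested rectangles $\{0\}\times I_i\subset R^0\subset\dots\subset R^k\subset R_T$ whose sides and margins are comparable to the sides of $R_T$. Let $E_j$ be the quantity $E$ of Lemma \ref{transport} for $u$ and $R^j$. Apply that lemma to $u^2$, with a nonnegative test function on $R^j$ that equals $1$ on a neighbourhood of $R^{j-1}$. As $T/d$ is comparable to $M_i$, we get
\[
E_{j-1}\le b^C\big(\sqrt{M_iE_j}+M_i\big).
\]
Since $E_k\le r^C$, iteration gives $E_0\le b^Cr^{C2^{-k}}M_i$. Now apply the lemma to $u$ on $R^0$, with a nonnegative test function equal to $1$ on $\{0\}\times I_i$. This bounds the contribution of $I_i$ to \eqref{q} by $b^Cr^{C2^{-k}}M_i$. As $k$ and $\eta$ are arbitrary, \eqref{q} follows.

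\emph{Step 2: the flux of one inserted hole.} We show that
\begin{equation}\label{reg}
|\nu_G(a)|\prec d_0+r^{-\kappa}M,\qquad\nu_G(a^2)\prec d_0M+r^{-\kappa}M^2 .
\end{equation}
A walk that stays in its rectangle recrosses time $0$ in the opposite direction. So, after $x\in Y$, the next probe of $Y$ has the sign of $x$ with probability at most $q(x)$.

Let $\Pi$ be the transition matrix of the successive probes of $Y$ traversed by the walk stopped at marked edges, and write $\Gamma=\Gamma_G$. Decomposing at the first and at the last transition,
\[
\Gamma(x,x)-1=\sum_{x'}\Pi(x,x')\Gamma(x',x)=\sum_{x'}\Gamma(x,x')\Pi(x',x).
\]
Lemma \ref{pins}(ii) therefore gives
\[
\nu_G(a)=\frac1{2N}\sum_{x,x'\in Y}\big(\eps(x)+\eps(x')\big)\Pi(x,x')\Gamma(x',x).
\]
Only equal signs contribute. By Lemma \ref{green}(iii), the probes $x$ near the ends of $I$ contribute $\prec d_0$. For any other $x$, the walk must first leave its rectangle, reaching distance $d_0/4$. By Lemma \ref{green}(ii),(iii), its expected number of later traversals of $x$ is $\prec r^{-\kappa}$. With \eqref{q}, this proves the first bound.

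For the second, let $\psi(v)$ be half the expected sign of the first probe of $Y$ traversed by the walk from $v$, ignoring marks. Put $\psi=0$ on components that miss $Y$. Define
\[
w(e)=\eps(e)\one_Y(e)+\psi(e^+)-\psi(e^-),\qquad w_1=w\one_{Y^c},\qquad w_2=w\one_Y .
\]
Then $w(\ell)=Na(\ell)$ for every loop, and $|w_2(x)|=|\eps(x)/2+\psi(x^+)|\le q(x)$. The function $w_1$ sums to zero over the edges leaving any vertex. Consequently
\[
Q(w_1)=\sum_ew_1(e)^2=\sum_{e\notin Y}\big(\psi(e^+)^2-\psi(e^-)^2\big)
=\sum_{x\in Y}\big(\tfrac14-\psi(x^+)^2\big)\le\sum_{x\in Y}q(x).
\]
In $Q(w_2)$, separate the pairs at distance less than $d_0$ from the others. Lemma \ref{green} and \eqref{q} give $Q(w_2)\prec N^2(d_0M+r^{-\kappa}M^2)$. Finally $N^2\nu_G(a^2)\le2Q(w_1)+2Q(w_2)$ by Lemma \ref{pins}(ii). This proves \eqref{reg}.

\emph{Step 3: summation over holes.} Call a graph \emph{regular} if it satisfies \eqref{reg} with ``$\le r^\eta$'' in place of ``$\prec$''. Then $G$ is regular w.h.p. So is $G\cup\ell$, for every hole $\ell$ that touches $G$ and meets $Y_I$. Indeed, by \eqref{insert}, the probability that this fails for the hole through a given $x$, while $\Gamma_{G^x}(x,x)\le r$, is at most $2r\,\mu(G\text{ is not regular})$. Lemma \ref{green}(iii) handles the remaining event.

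W.h.p.\ the holes that do not touch $G$ have diameter less than $b$. For these, $a(\ell)=0$ unless $\ell$ lies near an end of $I$, so their values $|a(\ell)|$ sum to at most $Cb$. Also $\sum_\ell|a(\ell)|\le r$ always. Now write
\[
X^2+\sum_\ell a(\ell)^2=\sum_\ell\big(a(\ell)X(G\cup\ell)+2a(\ell)^2\big),
\]
and apply \eqref{insert} to the holes touching $G$ for which $G\cup\ell$ is regular. This gives
\[
\E\Big[X^2+\sum_\ell a(\ell)^2\Big]\le2\,\E\big[X\nu_G(a)+2\nu_G(a^2);\ G\text{ regular}\big]+Cb(B+b).
\]
Insert \eqref{M} and \eqref{reg}, use $d_0\le r^{\gamma-\kappa}$, and take $\eta$ small. Maximizing over $I$, we obtain $B^2\le Cr^{-\kappa/2}(r^\gamma+B)^2$. Since $r\ge N$ is large, the proposition follows.
\end{proof}

\subsection{Transience on the lattice left by the holes}

So far all decay exponents have been at most $\alpha$. The orientation now yields a better one. The probability that the holes cancel the orientation is only a small negative power of the scale, but the last bound of Lemma \ref{gauss} makes that sufficient.

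\begin{proposition}\label{gain}
Every tile $Y$ of height $d$, with $N\le d\le L^{\alpha/10^4}$, satisfies $\sigma(Y)\le|Y|^2d^{-\gamma/5}$.
\end{proposition}

\begin{proof}
We work at scale $r=d^{100/\alpha}$, and may assume that the tile contains time $0$. Take nested tiles $Y=R_0\subset\dots\subset R_k$ of heights $d_j=2^jd$ and lengths $T_j$, with $r/2<d_k\le r$.

By \eqref{W}, the middle third of the lines of $R_j$ contains an interval $I'$ with $|\eps(I')|\ge cd_j^\gamma$. Let $\varphi_j$ be $\one_{I'}$ convolved twice with the uniform law on $\lfloor c'd_j\rfloor$ consecutive integers starting at $0$. It has the smoothness required of a test function, and it is an average of indicators of intervals. For small $c'$, the upper bound in \eqref{W} gives $|\sum_y\eps_y\varphi_j(y)|\ge2c_1d_j^\gamma$ for some $c_1>0$. Let $\Phi_j$ be the corresponding function $\Phi$.

Call $G'$ \emph{open} if, for all $j$,
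\[
\Psi_{R_j}\le3Kd_j^\gamma\qquad\text{and}\qquad|\Phi_j(0)|\ge c_1d_j^\gamma .
\]
Let $O$ be the event that $G$ is open and that $G\cup\ell$ is open for every hole $\ell$. Proposition \ref{flux} and Chebyshev's inequality give
\begin{equation}\label{O}
\mu(O^c)\le C\sum_jd_j^{-\kappa/2}\le Cd^{-\kappa/2}.
\end{equation}

Fix $x\in Y$, suppose that $G^x$ is open, and let $u=p^x$. By \eqref{cons} and Lemma \ref{current}, at all times $n$ of $R_j$,
\[
|\Phi_j(n)-\Phi_j(0)|\prec\sqrt{T_j/d_j}\le Cd_j^{\gamma/4}.
\]
Let $u_j$ be a median of $\bar U$ on $R_j$. Choose $\chi$ with $\chi'(n)=T_j^{-1}\operatorname{sgn}(\bar U(n)-u_j)$, assigning values in $[-1,1]$ to the sign at ties so that $\sum_n\chi'(n)=0$. By \eqref{energy}, $\|\Delta\tilde u\|_1\le2$ and $E\le4$. Lemma \ref{transport} therefore gives
\[
\frac{|\Phi_j(0)|}{T_j}\sum_n|\bar U(n)-u_j|\prec d_j^{3\gamma/4}.
\]
By the Poincar\'e inequality in $y$, the mean of $|U-\bar U|$ on $R_j$ is $\prec\sqrt{d_j/T_j}\le d_j^{-\gamma/4}$. Hence the mean of $|U-u_j|$ on $R_j$ is $\prec d_j^{-\gamma/4}$. Consecutive tiles have comparable sizes, so also $|u_j-u_{j+1}|\prec d_j^{-\gamma/4}$.

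Lemma \ref{point} at scale $\sqrt r$ shows that $U\prec N^2r^{-\alpha/16}\le1/d$ on all but a fraction $C/r$ of $R_k$. Thus $u_k\prec d^{-\gamma/4}$. Summing over $j$, the mean of $U$ on $R_0$ is $\prec d^{-\gamma/4}$. The function $p^x$ vanishes outside the component of $x$, and a small component has at most $CNb^2$ probes. So Lemma \ref{geom}(ii) yields
\[
\sum_{x'\in Y\cap G^x}p^x(x'^+)\prec|Y|d^{-\gamma/4}\qquad\text{when $G^x$ is open.}
\]
Use \eqref{hit} and $d\mu/d\mu^x\le2$, and sum over $x$. This gives $\E[W_1;O]\le C|Y|^2d^{-2\gamma/9}$. On the other hand, Cauchy--Schwarz, Lemma \ref{gauss} and \eqref{O} give
\[
\E[W_1;O^c]\le Cd^{-\kappa/4}\big(\sigma(Y)+|Y|\big).
\]
The two left sides add up to $\sigma(Y)$. Since $d\ge N$ is large, the term in $\sigma(Y)$ can be absorbed, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

Fix a large $N$ and any $h_0>0$. We first record a crude bound that does not use (H). For $h\ge h_0$ and $s=|x-x'|$,
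\begin{equation}\label{crude}
g(x',x)\le C(N,h_0)/(1+s).
\end{equation}
Indeed, given the links and bijections, an arc of length $t$ is unmarked with probability at most $2e^{-ht}$. An arc from $x'$ to $x$ of length less than $\sqrt s$ uses links on $s$ consecutive bonds, at times whose successive distances sum to less than $\sqrt s$. By Poisson domination, such links exist with probability at most $2(N\sqrt s)^s/s!$. This proves \eqref{crude}.

Let $L$ be large in terms of $N$ and $h_0$, and suppose that (H) holds at some $h\ge h_0$. Then (T$_{\gamma/5}$) holds. It is trivial for $d\le N$, it follows from Proposition \ref{gain} for $N\le d\le L^{\alpha/10^4}$, and it follows from \eqref{crude} for larger $d$. We now bound $g(x',x)$ in three ranges of $s$.
\begin{itemize}
\item For every $s$, \eqref{hit} and Lemma \ref{green}(i) give
\begin{equation}\label{near}
g(x',x)\le C_\eta N^{\eta-1}\qquad\text{for every }\eta>0 .
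\end{equation}
In particular $g\le\frac12N^{-1/2}$, which is at most $\frac12s^{-\alpha}$ when $s\le N^{200/\gamma}$.
\item For $N^{200/\gamma}\le s\le L^{1/100}$, \eqref{hit} and Lemma \ref{point} with $a=\gamma/5$ give
\[
g(x',x)\le CN^2s^{-\gamma/50}\le Cs^{-\gamma/100}\le\tfrac12s^{-\alpha}.
\]
\item For $s>L^{1/100}$, \eqref{crude} gives $g\le\frac12s^{-\alpha}$.
\end{itemize}
So (H) implies (H) with a factor $\frac12$. For fixed $L$, the function $g$ is continuous in $h$ and tends to $0$ as $h\to\infty$, by dominated convergence. The set of $h\in[h_0,\infty)$ at which (H) holds is therefore nonempty, closed and open. Hence (H) holds at $h_0$, and so do \eqref{near} and Proposition \ref{flux}.

Take a weak limit of $\langle\cdot\rangle$ as $L\to\infty$, and then a weak limit $\omega$ as $h_0\downarrow0$. The inverse temperature diverges, and the interaction converges locally to that of $H/(50N)$. So $\omega$ is a ground state of $H$ \cite[Proposition 5.3.25]{BR}.

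Put $D_y=S-\eps_yS^3_y\ge0$. By \eqref{mag} and \eqref{near}, $\omega(D_y)\le C_\eta S^\eta$. For $y\ne y'$,
\[
\eps_y\eps_{y'}S^3_yS^3_{y'}\ge S^2-S(D_y+D_{y'}),\qquad(S_y^1)^2+(S_y^2)^2\le S+2SD_y .
\]
With Cauchy--Schwarz for the transverse components, and $\eta=\delta/2$, this gives the first two assertions for large $S$. Finally,
\[
\sum_{y\in I}\langle S^3_y\rangle=S\big(\eps(I)-\E X_I\big),
\]
and the last assertion follows from \eqref{W} and Proposition \ref{flux}.\qed

\section{Examples}

Let $2\le s<q$ be integers. Suppose that $\Z$ has nested partitions into intervals of length $q^k$, $k\ge0$, and that $\eps$ sums to $\pm s^k$ on each interval of level $k$. Then \eqref{W} holds with $\gamma=\log s/\log q$. Indeed, any interval $I$ is a disjoint union of at most $2q$ intervals of each level $k\le\log_q|I|$, and it contains one of length at least $|I|/(2q)$. Since \eqref{W} concerns only finite words, it passes to every sequence in the orbit closure under the shift. The same applies if one starts from a one-sided sequence.

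\medskip\noindent{\bf 1. The Rudin--Shapiro system.} Let $\eps_y=(-1)^{b(y)}$, where $b(y)$ counts the occurrences of $11$ in the binary expansion of $y\ge0$. Put $P_0=Q_0=1$ and
\[
P_{j+1}=P_j+z^{2^j}Q_j,\qquad Q_{j+1}=P_j-z^{2^j}Q_j .
\]
On an aligned block of length $2^j$, the sequence lists the coefficients of $\pm P_j$ or $\pm Q_j$. Since $P_{2k}(1)=Q_{2k}(1)=2^k$, the criterion applies with $q=4$ and $s=2$. Every orientation in this subshift therefore gives an ordered chain at large spin. The exponent is $\gamma=\frac12$, as for independent signs.

\medskip\noindent{\bf 2. Generalized Morse substitutions.} Take a word $w\in\{-1,1\}^q$ with sum $s$, and iterate the substitution $\pm1\mapsto\pm w$. The criterion applies, and the resulting exponents are dense in $(0,1)$.

\medskip\noindent{\bf 3. Random substitutions.} Take $q=s^2$, and at each step replace each letter $\pm1$ by an independent uniform word of length $q$ and sum $\pm s$. Placing the origin uniformly and passing to a limit gives a stationary random orientation that satisfies \eqref{W} with $\gamma=\frac12$. As $s\to\infty$, its finite-dimensional laws converge to those of independent symmetric signs. The threshold $S_0$ depends on $s$.

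\section{Comments}

We have not proved the prediction of \cite{FJN} for exactly independent signs. Such a sequence contains arbitrarily long alternating stretches. In them holes should be dense, and Lemma \ref{geom} should fail. One would need quantitative lower bounds on the connectivity of $G$ across these stretches, and across groups of nearby ones. Ferromagnetic stretches of unbounded length also violate the upper bound in \eqref{W}.

Large spin is used to make holes rare at bounded scales, and our argument says nothing about $S=\frac12$. The decay exponents above are far from optimal. Spin-wave theory suggests a bounded deficit $S-\eps_y\omega(S_y^3)$, transverse correlations of order $r^{-\gamma}$ at distance $r$, and dynamical exponent $1+\gamma$. It would be interesting to know how closely order in the chain follows the exact transience criterion of \cite{Br}.

\begin{thebibliography}{99}
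\bibitem{AN} M. Aizenman, B. Nachtergaele. Geometric aspects of quantum spin states. Comm. Math. Phys. 164 (1994).
\bibitem{Bh} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{BBL} J. Borcea, P. Br\"and\'en, T. M. Liggett. Negative dependence and the geometry of polynomials. J. Amer. Math. Soc. 22 (2009).
\bibitem{BP} A. Bou-Rabee, Y. Peres. The randomly oriented Manhattan lattice in 2D is transient. arXiv:2609.07621.
\bibitem{BR} O. Bratteli, D. W. Robinson. \emph{Operator Algebras and Quantum Statistical Mechanics 2}. Springer, 1997.
\bibitem{Br} J. Br\'emont. On planar random walks in environments invariant by horizontal translations. Markov Process. Related Fields 22 (2016).
\bibitem{CP} M. Campanino, D. Petritis. Random walks on randomly oriented lattices. Markov Process. Related Fields 9 (2003).
\bibitem{CP2} M. Campanino, D. Petritis. On the physical relevance of random walks: an example of random walks on a randomly oriented lattice. arXiv:math/0201130.
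\bibitem{CGPS} F. Castell, N. Guillotin-Plantard, F. P\`ene, B. Schapira. A local limit theorem for random walks in random scenery and on randomly oriented lattices. Ann. Probab. 39 (2011).
\bibitem{FJN} M. Fava, J. L. Jacobsen, A. Nahum. Heisenberg spin chain with random-sign couplings. Proc. Natl. Acad. Sci. USA 121 (2024), e2401292121.
\bibitem{GK} H.-O. Georgii, T. K\"uneth. Stochastic comparison of point random fields. J. Appl. Probab. 34 (1997).
\bibitem{GL} N. Guillotin-Plantard, A. Le Ny. Transient random walks on 2D-oriented lattices. Theory Probab. Appl. 52; arXiv:math/0601102.
\bibitem{KT} T. Koma, H. Tasaki. Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models. Phys. Rev. Lett. 68 (1992).
\bibitem{LM} E. Lieb, D. Mattis. Ordering energy levels of interacting spin systems. J. Math. Phys. 3 (1962).
\bibitem{Na} A. Nahum. Continuous symmetry breaking in 1D spin chains and 1+1D field theory. arXiv:2506.21540.
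\bibitem{Ne} C. M. Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. Comm. Math. Phys. 41 (1975).
\bibitem{OA} OpenAI. Spontaneous magnetization in the quantum Heisenberg ferromagnet. Preprint, 2026, github.com/openai/math.
\bibitem{Ra} B. R\'ath. A short proof of the phase transition for the vacant set of random interlacements. Electron. Commun. Probab. 20 (2015).
\bibitem{Sh} B. S. Shastry. Bounds for correlation functions of the Heisenberg antiferromagnet. J. Phys. A 25 (1992).
\bibitem{Ti} \'A. Tim\'ar. Boundary-connectivity via graph theory. Proc. Amer. Math. Soc. 141 (2013).
\bibitem{To} B. T\'oth. Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet. Lett. Math. Phys. 28 (1993).
\bibitem{U} D. Ueltschi. Random loop representations for quantum spin systems. J. Math. Phys. 54 (2013).
\bibitem{WKL} H. Watanabe, H. Katsura, J. Y. Lee. Spontaneous breaking of U(1) symmetry at zero temperature in one dimension. arXiv:2310.16881.
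\bibitem{WFSL} E. Westerberg, A. Furusaki, M. Sigrist, P. A. Lee. Random quantum spin chains: a real-space renormalization group study. Phys. Rev. Lett. 75 (1995).
\bibitem{X1} Infinite cycles and the Poisson--Dirichlet law for random interchange. arXiv:2612.42698.
\bibitem{X2} Transition counts, stationary responses and the bootstrap for countable Markov chains. arXiv:2612.42987.
\end{thebibliography}

\end{document}
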